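\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,array}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremn}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{case}{Case}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\me}{\widetilde{\alpha}}

\begin{document}

\title[The birational type of VSP]{The birational type of\\ Varieties of Sums of Powers in many variables}
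\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a general form of degree $d$ in $n+1$ variables, with $3\le d\le n+1$ and $n\ge 30$. We determine the Kodaira dimension of the Variety of Sums of Powers $VSP(F,h)$ for every $h$. It is of general type, birationally Calabi--Yau, or rationally connected, according as $h+n+1$ is smaller than, equal to, or larger than $\binom{n+d}{d-1}$. For this we realize $VSP$ as a finite quotient of a Fano scheme of linear spaces, and bound its singularities by means of oscillatory integrals.
\end{abstract}

\maketitle

\section*{Introduction}

Sylvester and Hilbert found forms that can be written in only one way as a sum
$$F=l_1^d+\dots+l_h^d$$
of a prescribed number of powers of linear forms. Usually the decompositions move, and they fill up the \emph{Variety of Sums of Powers} $VSP(F,h)$. For a general form $F$ of degree $d$ in $n+1$ variables, Alexander and Hirschowitz \cite{AH} computed the dimension of this variety. The next thing to ask for is its place in the birational classification. Here are some of the cases in which the answer is known.

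\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
$d$ & $n$ & $h$ & $VSP(F,h)$ & Reference\\
\hline
2 & any & $\ge n+1$ & unirational & Massarenti and Mella \cite{MM}\\
4 & 2 & 6 & Fano threefold & Mukai \cite{Mu}\\
3 & 4 & 8 & Fano fivefold & Ranestad and Schreyer \cite{RS}\\
6 & 2 & 10 & K3 surface & Mukai \cite{Mu}\\
3 & 5 & 10 & symplectic fourfold & Iliev and Ranestad \cite{IR}\\
\hline
\end{tabular}
\end{center}

Massarenti and Mella \cite{MM} raised the problem of finding a general birational behaviour, and proposed rational connectedness as the answer. We solve their problem for every degree $d\ge3$ and every $h$, as soon as $n\ge\max\{d-1,30\}$.

\begin{theoremn}\label{thn:1}
Let $n\ge 30$ and $3\le d\le n+1$, let $F\in\C[x_0,\dots,x_n]_d$ be general, and put
$$h_0=\binom{n+d}{d-1}-n-1 .$$
\begin{itemize}
\item[a)] If $h>h_0$, then $VSP(F,h)$ is irreducible and rationally connected.
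\item[b)] $VSP(F,h_0)$ is birational to an irreducible projective variety with canonical singularities and torsion canonical class. In particular its Kodaira dimension is zero.
\item[c)] If $\frac1{n+1}\binom{n+d}{d}<h<h_0$, then every irreducible component of $VSP(F,h)$ is of general type.
\end{itemize}
\end{theoremn}

For the remaining values of $h$ the variety is finite or empty. For cubics $h_0=\binom{n+2}2+1$, and in general $h_0$ is about $d$ times the generic rank. Thus general type prevails far beyond minimal decompositions. Part c) contradicts the rational connectedness theorem of \cite{MM} in every degree $d\ge3$, see Remark \ref{rem:MM}. The table shows that some lower bound on $n$ is necessary. The value $30$ has not been optimized.

We identify the decompositions of $F$ with $n$-planes on the hypersurface $y_1^d+\dots+y_h^d=F(x)$. The canonical class of its Fano scheme changes sign at $h=h_0$. The difficulty is that this scheme is singular, and that we need its quotient by a large finite group. After specializing $F$, the first issue is settled by the following result.

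\begin{theoremn}\label{thn:2}
The Fano scheme of $n$-planes on the Fermat hypersurface of degree $d$ in $\P^{m-1}$ is irreducible, has the expected dimension and has rational singularities in each of the following cases:
\begin{itemize}
\item[a)] $d\ge4$, $n\ge1$ and $m\ge\binom{n+d}{d-1}$;
\item[b)] $d\ge3$, $n\ge30$ and $m\ge\binom{n+d}{d-1}-1$.
\end{itemize}
Consequently Theorem \ref{thn:1}.a) also holds for all $d\ge4$ and $n\ge1$.
\end{theoremn}

Beheshti and Riedl \cite{BR} proved irreducibility and the dimension statement for all smooth hypersurfaces, with about twice as many variables when $n$ is large compared with $d$. Glazer and Hendel \cite{GH} showed, in great generality, that sums of sufficiently many copies of a morphism have fibers with rational singularities. Singularities of spaces of curves have been studied with the circle method, see \cite{GHL}. For Theorem \ref{thn:1}, however, we have to reach the exact number of variables at which the canonical class vanishes.

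Section \ref{sec:fano} reduces Theorem \ref{thn:2} to a local statement about linear forms spanning the whole space. Section \ref{sec:curve} treats linear forms lying on a rational normal curve. Section \ref{sec:span} passes from these to arbitrary spanning ones. It uses the $p$-adic criterion of Aizenbud and Avni \cite{AA} and an adaptation of the broad--narrow argument of Bourgain and Guth \cite{BG}. The integrals involved are relatives of the singular integral of Tarry's problem, see \cite{BGZZ}. Section \ref{sec:quot} deals with the quotient, by a version of the Reid--Tai criterion for singular complete intersections; compare \cite{KL} for smooth varieties.

\section{Notation and Preliminaries}\label{sec:pre}

We work over $\C$, with $n\ge1$ and $d\ge3$. Let $V$ be the space of linear forms in $x_0,\dots,x_n$, with standard basis $e_0,\dots,e_n$. Put
$$N=\dim S^dV=\binom{n+d}{d},\qquad K=K(n,d)=\binom{n+d}{d-1}=\frac{dN}{n+1}.$$
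Then $K(n,d)=K(n-1,d)+K(n,d-1)$, and $\det S^d\gamma=(\det\gamma)^K$ for $\gamma\in\GL(V)$. Our main object is the map
$$\Phi_k:V^k\to S^dV,\qquad (l_1,\dots,l_k)\mapsto l_1^d+\dots+l_k^d .$$
We view $g\in S^dV^*$ as a polynomial on $V$, so that $\langle g,\Phi_k(l)\rangle=\sum g(l_i)$. In suitable coordinates the components of $\Phi_k$ are the sums of monomials $\sum_i l_i^\alpha$, $|\alpha|=d$.

\begin{definition}
$VSP(F,h)$ is the closure in $\Hilb_h(\P(V))$ of the sets of $h$ distinct points $[l_1],\dots,[l_h]$ with $F=\sum l_i^d$.
\end{definition}

The group $G_h=\mu_d^h\rtimes\mathfrak S_h$ acts on $\Phi_h^{-1}(F)$. For general $F$, every component of this fiber meets any given dense open subset of $V^h$. Hence $\Phi_h^{-1}(F)/G_h$ dominates $VSP(F,h)$. If $h\le N$ the powers $l_i^d$ are generically independent, and the two are birational.

A morphism is \emph{FRS} at a point if it is flat there and its fiber has rational singularities there. By Elkik \cite{El} this is an open condition, and the source of an FRS morphism has rational singularities when the target does. We often use the following consequence. Let $Z$ be cut out by $r$ equations in a smooth variety, and suppose that $c$ further equations cut out a scheme of codimension $r+c$ with rational singularities at $x$. Then $Z$ has codimension $r$ and rational singularities at $x$. For local complete intersections, rational and canonical singularities are the same.

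\begin{definition}
Let $X$ be smooth. A morphism $\varphi:X\to\A^r$ is \emph{mild} at $x$ if $(y,y')\mapsto\varphi(y)-\varphi(y')$ is FRS at $(x,x)$.
\end{definition}

Smooth morphisms are mild. Mildness is an open condition, also when $\varphi$ varies in a family, and it is \'etale local on $X$.

\begin{lemma}\label{lem:mild}
a) If the restriction of $\varphi$ to a smooth subvariety through $x$ is mild at $x$, so is $\varphi$.

b) Let $\varphi(y_1,y_2)=(\varphi_1(y_1,y_2),\varphi_2(y_2))$. If $\varphi_2$ is mild at $x_2$ and $\varphi_1(\cdot,x_2)$ is mild at $x_1$, then $\varphi$ is mild at $(x_1,x_2)$.
\end{lemma}
\begin{proof}
Part a) is the consequence of Elkik's theorem just stated. In b), the projection of $\{\varphi(y)=\varphi(y')\}$ to $\{\varphi_2(y_2)=\varphi_2(y_2')\}$ is FRS at the given point, since its fiber is a complete intersection with rational singularities. Elkik's theorem applies again.
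\end{proof}

Let $\F$ be a $p$-adic field, with ring of integers $\O$, uniformizer $\varpi$ and residue field $\F_q$. Fix an additive character $\psi$ which is trivial on $\O$ but not on $\varpi^{-1}\O$, and give $\O$ volume one. Let $\varphi$ be a polynomial map defined over $\Q$. We use \cite[Theorem 3.4]{AA} in the following form. If $\varphi$ is FRS at all points of a compact open set $U\subset\F^a$, then it pushes the Haar measure of $U$ to a measure with continuous density. Conversely, let $x$ be an algebraic point. Suppose that every number field over which $x$ is defined embeds in some $\F$ in which $x$ has a compact open neighbourhood $U$ with this continuity property. Then $\varphi$ is FRS at $x$.

A measure with integrable Fourier transform has continuous density, and the converse holds if the transform is nonnegative. Hence mildness is characterized in the same way by the condition
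\begin{equation}\label{eq:L2}
g\mapsto\int_U\psi(\langle g,\varphi(y)\rangle)\,dy\quad\text{is square integrable.}
\end{equation}
For the direct implication, cut $U$ into boxes $U'$ so small that $U'\times U'$ lies in the FRS locus. The Cauchy--Schwarz inequality now gives the next lemma at algebraic points. It follows at all points, because the loci involved are defined over $\Q$.

\begin{lemma}\label{lem:CS}
If $\Phi_k$ is mild at $l$ and at $l'$, then $\Phi_{2k}$ is FRS at $(l,l')$. \qed
\end{lemma}

We write $A_X(E)$ for the log discrepancy of a prime divisor $E$ over $X$.

\begin{lemma}\label{lem:pull}
Let $X$ be a local complete intersection, $B$ smooth, and $\pi:X\to B$ FRS at $x$. If $(B,\mathfrak a^t)$ is log canonical, then $A_X(E)\ge t\ord_E(\pi^*\mathfrak a)$ for every $E$ whose center contains $x$.
\end{lemma}
\begin{proof}
Shrink $X$ so that $\pi$ is FRS, and take a log resolution $B'\to B$ of $\mathfrak a$. Then $X'=X\times_BB'$ is FRS over $B'$, hence normal, and $K_{X'/X}$ is the pull-back of $K_{B'/B}$. The preimage of each stratum of the normal crossing divisor on $B'$ has canonical singularities. By inversion of adjunction \cite{Kk}, applied repeatedly, the preimage of this divisor is a log canonical boundary on $X'$. The inequality follows.
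\end{proof}

\section{\textit{VSP} and Fano schemes}\label{sec:fano}

Put $m=h+n+1$, and let $X_F\subset\G(n,m-1)$ be the Fano scheme of $n$-planes on
$$\{y_1^d+\dots+y_h^d-F(x_0,\dots,x_n)=0\}\subset\P^{m-1}.$$
The planes that are graphs $y_i=l_i(x)$ form an open subset of $X_F$, which is exactly $\Phi_h^{-1}(F)$. The action of $G_h$ extends to $X_F$. The scheme $X_F$ is the zero locus of a section of $S^d\mathcal S^*$, where $\mathcal S$ is the tautological bundle. So, whenever it has the expected codimension $N$,
\begin{equation}\label{eq:can}
\omega_{X_F}\cong\O_{X_F}(K-m).
\end{equation}

For $F=-\sum x_j^d$ we get the Fano scheme $X$ of the Fermat hypersurface, and we then call all the coordinates $y_1,\dots,y_m$. A point of $X$ is a subspace $\Lambda\subset\C^m$ of dimension $n+1$. A basis of $\Lambda$ identifies the restrictions $l_i=y_i|_\Lambda$ with elements of $V$. Thus the frame bundle of $X$ is
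$$\widetilde X=\{l\in V^m \mid \Phi_m(l)=0,\ \text{the $l_i$ span }V\}.$$

\begin{definition}
Let $\lambda=\lambda(n,d)$ be the least $k\ge n+1$ such that $\Phi_k$ is mild at every $k$-tuple spanning $V$.
\end{definition}

\begin{proposition}\label{pro:freeze}
Every $l\in\widetilde X$ contains two disjoint bases of $V$. Let $S\subset\{1,\dots,m\}$ avoid these bases, and assume $m-|S|\ge2\lambda$. Then at $l$ the scheme $\widetilde X$ has codimension $N$ and rational singularities, and the projection $\widetilde X\to V^S$ is FRS.
\end{proposition}
\begin{proof}
Let $U\subset V$ be a subspace of codimension $r$, and let $s$ be the number of $l_i$ outside $U$. The annihilator of $U$ in $\Lambda$ has dimension $r$ and lies on the cone over a smooth Fermat hypersurface in $s$ variables. Hence $s\ge2r$. By Edmonds' base packing theorem \cite{Ed}, these inequalities are equivalent to the existence of two disjoint bases.

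Enlarge the bases to two disjoint $\lambda$-tuples avoiding $S$, and fix all the other $l_i$. By Lemma \ref{lem:CS} this slice of $\widetilde X$ has the expected dimension and rational singularities. We conclude by Elkik's theorem.
\end{proof}

The next two sections prove the following estimate.

\begin{theorem}\label{th:lambda}
We have $2\lambda\le K$ for $d\ge4$ and $n\ge1$. For $n\ge30$ we have
$$2\lambda\le K-20\quad\text{if }d=3,\qquad 2\lambda\le K-1-n-2d\quad\text{if }d\ge4.$$
\end{theorem}

\section{Powers along a rational normal curve}\label{sec:curve}

Let $C\subset V$ be the affine curve $c(t)=(1,t,\dots,t^n)$.

\begin{definition}
Let $\kappa=\kappa(n,d)$ be the least $k$ such that $\Phi_k$ is mild at some point of $C^k$.
\end{definition}

For instance $\kappa(1,d)\le\lceil(d+1)/2\rceil$, because with this many distinct points $\Phi_k$ is smooth.

\begin{lemma}\label{lem:curve}
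If an irreducible variety $Z\subset V$ spans $V$, then $\Phi_\kappa$ is mild at the general point of $Z^\kappa$.
\end{lemma}
\begin{proof}
We may replace $Z$ by an irreducible curve in it which spans $V$. In suitable linear coordinates, a branch at a general point is $\gamma_j(t)=t^j+O(t^{j+1})$, $0\le j\le n$. Then $\operatorname{diag}(\epsilon^{-j})\gamma(\epsilon t)$ tends to $c(t)$ as $\epsilon\to0$. The non-mild locus is closed and $\GL(V)$-invariant. If it contained $Z^\kappa$, it would contain $C^\kappa$.
\end{proof}

The following step is in the spirit of the Horace method of \cite{AH}.

\begin{proposition}\label{pro:horace}
For $n\ge2$ and $d\ge4$ we have $\kappa(n,d)\le\lambda(n-1,d)+\kappa(n,d-1)$.
\end{proposition}
\begin{proof}
Let $H=\{\xi=0\}$ be the linear hyperplane spanned by $n$ points of $C$. Place a first group of $\lambda(n-1,d)$ vectors at these points, using all of them, and let them vary only in $H$. Place a second group of $\kappa(n,d-1)$ vectors at general points of $C$.

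The components of $\Phi$ given by $g=\xi g'$, with $g'\in S^{d-1}V^*$, involve only the second group. They read $\sum g'(\xi(l_i)^{1/(d-1)}l_i)$. The substitution $l\mapsto\xi(l)^{1/(d-1)}l$ is \'etale off $H$, and takes $C$ to a spanning curve. So these components define a mild map, by Lemma \ref{lem:curve}. With the second group fixed, the remaining components are the sum of $d$-th powers on $H$ plus a constant. This map is mild by the definition of $\lambda$. Now apply Lemma \ref{lem:mild}.
\end{proof}

To start the induction we need cubics. Put
$$\ell=1,0,1,2,4,6\quad\text{for } n=2,\dots,7,\qquad \ell=\Big\lfloor\frac{9n^2-30n+73}{48}\Big\rfloor+1\quad\text{for }n\ge8.$$

\begin{proposition}\label{pro:cubic}
For $n\ge2$ we have $\kappa(n,3)\le 2n-1+\ell$.
\end{proposition}

By polarization, a cubic $g$ is the same as a symmetric polynomial
$$p(t_1,t_2,t_3)=g(c(t_1),c(t_2),c(t_3))$$
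of degree at most $n$ in each variable. Let $W$ be the space of cubics singular along $C$. The condition $g\in W$ means $p(t,t,u)=0$, and then $p$ is divisible by $\Delta^2=\prod_{i<j}(t_i-t_j)^2$. In particular $W=0$ for $n\le3$.

Put $r=n-1$, and let $E$ be the space of polynomials of degree less than $r$. For $z\in\C$ and $g\in W$, the quadratic form $g(c(z),\cdot,\cdot)$ on $V/\langle c(z),c'(z)\rangle\cong E^*$ is
$$H_z(g)=\frac{p(z,u,v)}{(u-z)^2(v-z)^2}\in S^2E .$$
It vanishes for $u=v$. Fix distinct $z_1,\dots,z_\ell$ and write $H_i=H_{z_i}$.

\begin{lemma}\label{lem:count}
Let $A_i\subset E$ be subspaces of dimensions $\rho_i$, and let
$$T=\{g\in W\mid H_i(g)\in A_i\cdot E\ \text{ for all } i\}.$$
If all $\rho_i$ vanish then $T=0$. Otherwise $\dim T<\sum\rho_i$.
\end{lemma}
\begin{proof}
We may assume $n\ge4$. Let $T_j\subset T$ be defined by $H_1=\dots=H_j=0$. The polynomial $p/\Delta^2$ has degree at most $r-3$ in $t_1$, and $\ell\ge r-2$. Hence $T_\ell=0$, which proves the first assertion.

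Let $E_j\subset E$ consist of the polynomials vanishing at $z_1,\dots,z_j$. Put $e=\dim E_j$ and $a=\dim(A_{j+1}\cap E_j)$. Then $H_{j+1}$ embeds $T_j/T_{j+1}$ in $(A_{j+1}\cap E_j)\cdot E_j$, a space of dimension $ae-\binom a2$. If $a\ge1$, restriction to $u=v$ has rank at least $a+e-1$ on this space, as one sees by looking at degrees. So $T_j=T_{j+1}$ if $a=0$, and otherwise
\begin{equation}\label{eq:step}
\dim T_j/T_{j+1}\le\binom{e-1}2-\binom{e-a}2=\binom{a-1}2+(a-1)(e-a).
\end{equation}
Now order the points at random. It suffices to show that a point with $\rho_i=\rho\ge1$ contributes less than $\rho$, on average, to the sum of the bounds (\ref{eq:step}).

Using only $a\le\min\{\rho,e\}$, its average contribution is at most
$$\frac1\ell\Big(\binom r3-\binom{r-\rho+1}3\Big).$$
This is less than $\rho$ for $(r,\ell)=(3,1),(4,2),(5,4),(6,6)$.

Let $n\ge8$, so that $\ell>r$, and put $b=r-\rho$. Draw the other $\ell-1$ points one at a time. Let $a_j$ be the dimension of the subspace of $A_i$ vanishing at the first $j$ of them. While $a_j>0$, call a draw a failure if it does not lower this dimension. After $j$ draws with $f$ failures we have $a_j=\rho-j+f$. The subspace has at most $r-a_j$ common zeros, so at most $r-a_j-j=b-f$ of the remaining points give a failure.

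Compare with drawing, without replacement, from an urn of $\ell-1$ balls of which $b$ are marked. The two processes can be coupled so that the number of failures never exceeds the number of marked balls drawn. For each $0\le s<\rho$, the expected number of times $j\in[0,\ell-1]$ at which exactly $s$ unmarked balls have been drawn is $\ell/(\ell-b)$. Moreover $e-a\le b$ in (\ref{eq:step}). Hence the average contribution is at most
$$\frac1{\ell-b}\sum_{a=1}^\rho\Big(\binom{a-1}2+b(a-1)\Big)=\frac1{\ell-b}\Big(\binom\rho3+b\binom\rho2\Big).$$
This is less than $\rho$ when $6\ell>-2\rho^2+(3r-6)\rho+3r+2$. The right hand side is at most $(9n^2-30n+73)/8$, so the inequality holds.
\end{proof}

\begin{lemma}\label{lem:bilinear}
Let $Y=(E^*)^\ell$. The scheme
$$Z=\Big\{(u,w)\in Y\times Y\ \Big|\ \sum_i H_i(g)(u_i,w_i)=0\ \text{ for all } g\in W\Big\}$$
has codimension $\dim W$ and rational singularities.
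\end{lemma}
\begin{proof}
Let $R=\C[t]/(t^{s})$ with $s\ge1$, and put $W_R=W\otimes R$ and $Y_R=Y\otimes R$. All dimensions are taken over $\C$. Stratify $W_R\setminus\{0\}$ by the elementary divisors of the matrices $H_i(g)$. On a stratum $\Sigma$, let $\rho_i(e)$ be the number of elementary divisors of $H_i(g)$ dividing $t^e$, for $0\le e<s$. The image of $H_i(g)$ has dimension $\sum_e\rho_i(e)$. We claim that
\begin{equation}\label{eq:stratum}
\dim\Sigma<\sum_{i,e}\rho_i(e).
\end{equation}

Let $g'$ be tangent to $\Sigma$ at $g$. Since $H_i(\Sigma)$ lies in a single orbit of $\GL_r(R)\times\GL_r(R)$, we have $H_i(g')=PH_i(g)+H_i(g)Q$ for some matrices $P,Q$. So the bilinear form $H_i(g')$ vanishes modulo $t^{e+1}$ on the module $\{u\mid H_i(g)u\equiv0 \bmod t^{e+1}\}$. The reduction of this module modulo $t$ has codimension $\rho_i(e)$ in $E^*$. Let $A_i(e)\subset E$ be its annihilator. If $g'=t^eg_e+\cdots$, it follows that $H_i(g_e)\in A_i(e)\cdot E$. Now filter the tangent space by the order in $t$, and apply Lemma \ref{lem:count} to each graded piece. Some $\rho_i(e)$ is positive because $g\ne0$, so we get (\ref{eq:stratum}).

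For $u\in Y_R$ let $\nu(u)=\dim\{g\in W_R\mid H_i(g)u_i=0\text{ for all }i\}$. By (\ref{eq:stratum}), the pairs $(u,g)$ with $g\ne0$ and $H_i(g)u_i=0$ for all $i$ form a set of dimension less than $\dim Y_R$. Thus $\{\nu=j\}$ has codimension greater than $j$, for every $j\ge1$. The fiber of the jet scheme $Z(R)$ over $u$ is a linear space of dimension $\dim Y_R-\dim W_R+\nu(u)$. All components of $Z(R)$ have dimension at least $2\dim Y_R-\dim W_R$, so $Z(R)$ is irreducible of this dimension.

For $s=1$ this shows that $Z$ is an irreducible complete intersection. It is smooth where $\nu=0$, hence reduced. A local complete intersection variety whose jet schemes are all irreducible has rational singularities, by Musta\c t\u a's theorem \cite{Ms}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:cubic}]
Take $k=2n-1+\ell$ distinct points $c(z_i)$. Near them use coordinates $l_i=s_ic(t_i)+y_i$, with $y_i\in\langle e_2,\dots,e_n\rangle$. Write $S^3V^*=W_0\oplus W_1\oplus W_2$, where $W_2=W$ and $W_1\oplus W_2$ is the space of cubics vanishing on $C$. Replace $y_i$ by $\epsilon y_i$, and divide the components given by $W_j$ by $\epsilon^j$. By openness, it is enough to prove mildness at $\epsilon=0$.

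At $\epsilon=0$ the $W_0$-components depend only on the $s_i$ and $t_i$. They define a smooth map, since a nonzero polynomial of degree at most $3n<2k$ cannot have $k$ double roots. By Lemma \ref{lem:mild} we may therefore fix $s_i=1$ and $t_i=z_i$, and drop these components. Put $u=y-y'$ and $w=y+y'$. The equations that remain to be studied are
\begin{align*}
\sum_i g(c(z_i),c(z_i),u_i)&=0\qquad(g\in W_1),\\
\sum_i g(c(z_i),u_i,w_i)&=0\qquad(g\in W).
\end{align*}
If $g$ vanishes on $C$, then $p(t,t,v)/(v-t)^2$ is a polynomial of degree at most $2n-2$ in $t$. If it vanishes for $2n-1$ values of $t$, then $g\in W$. Hence the first set of equations has maximal rank in the variables $u_i$ with $i>\ell$. Slicing by $w_i=0$ for $i>\ell$, we obtain the product of an affine space with the scheme $Z$ of Lemma \ref{lem:bilinear}. Elkik's theorem finishes the proof.
\end{proof}

\section{From the curve to spanning configurations}\label{sec:span}

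We now bound $\lambda$ in terms of $\kappa$.

\begin{theorem}\label{th:span}
Let $k\ge\max\{\kappa,n+1\}$, and put $\theta=\min\{1,\frac{k-\kappa}{n+1}\}$. If
\begin{equation}\label{eq:crit}
\theta\big((d-1)(n+1)-2\big)>K+n-2k,
\end{equation}
then $\lambda\le k$.
\end{theorem}

We need two lemmas. Fix equations with integer coefficients, of degree at most $D$, for the locus $B\subset V^\kappa$ where $\Phi_\kappa$ is not mild. Then $B$ makes sense over any field.

\begin{lemma}\label{lem:hyper}
There is a constant $c_0$ with the following property for all large $p$. Every set $S\subset\overline\F_p^{\,n+1}$ with $S^\kappa\subset B$ lies in a union of $c_0$ linear hyperplanes.
\end{lemma}
\begin{proof}
Replace $S$ by the zero set of all polynomials of degree at most $D$ vanishing on it. Arguing one factor at a time, we still have $S^\kappa\subset B$. For sets defined in degree at most $D$ the assertion is a first order statement about algebraically closed fields, so it suffices to prove it over $\C$. There the number of components of $S$ is bounded by B\'ezout's theorem, and no component spans $V$ by Lemma \ref{lem:curve}.
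\end{proof}

Let $\F$ be a $p$-adic field. Write each lattice $\Gamma\subset\O^{n+1}$ as $\gamma_\Gamma\O^{n+1}$. Let $\mathcal B_\Gamma$ be the lattice of forms $g$ of degree $d$ such that $g\circ\gamma_\Gamma$ has coefficients in $\O$, and let $\mathcal B_\Gamma^\perp$ be its dual lattice. We regard a matrix as the tuple of its columns, and put
$$P(\Gamma)=\vol\{(l,l')\in\GL_{n+1}(\O)^2\mid\Phi_{n+1}(l)-\Phi_{n+1}(l')\in\mathcal B_\Gamma^\perp\}.$$
The next lemma measures what we gain from the presence of a basis among the $l_i$.

\begin{lemma}\label{lem:lattice}
The series $\sum_\Gamma\vol(\Gamma)^s$ converges for $s>n$. The series $\sum_\Gamma\vol(\Gamma)^sP(\Gamma)$ converges for $s>1-d(n+1)$.
\end{lemma}
\begin{proof}
Lattices with elementary divisors $\varpi^{a_j}$, $a_0\ge\dots\ge a_n\ge0$, have volume $q^{-|a|}$. Their number is $O(q^{\sum_{j<t}(a_j-a_t)})$. The exponent is at most $n|a|$, which gives the first assertion.

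Since $P(\Gamma)$ depends only on $a$, we take $\Gamma=\bigoplus\varpi^{a_j}\O e_j$. For a set $\mathcal A$ of $(n+1)^2$ exponents of degree $d$, let $D_{\mathcal A}(l)$ be the Jacobian determinant of $(\sum_il_i^\alpha)_{\alpha\in\mathcal A}$. Put
$$Q(l)=\max_{\mathcal A}\ q^{\sum_{\alpha\in\mathcal A}a\cdot\alpha}\,|D_{\mathcal A}(l)|.$$
Write $l\sim l'$ for the symmetric relation defining $P(\Gamma)$. By the change of variables formula and B\'ezout's theorem, $\int_{l'\sim l}Q(l')\,dl'$ is bounded independently of $l$ and $a$. Since $2\le Q(l')/Q(l)+Q(l)/Q(l')$, we get
$$P(\Gamma)\ll\int_{\GL_{n+1}(\O)}\frac{dl}{Q(l)}.$$
The function $Q$ is invariant under permutations of the columns. It is also invariant under left multiplication by lower triangular matrices in $\GL_{n+1}(\O)$, since these preserve $\Gamma$. By Gaussian elimination it is enough to integrate over the upper unitriangular matrices $u=(u_{jt})$ with entries in $\O$.

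The rows of the Jacobian matrix are indexed by exponents $\alpha$, and its columns by pairs $(i,c)$ with $0\le i,c\le n$. The entries are $\alpha_c\,l_i^{\alpha-e_c}$, where $l_i=(u_{0i},\dots,u_{i-1,i},1,0,\dots,0)$. Every $D_{\mathcal A}(u)$ is weighted homogeneous if $u_{jt}$ has weight $t-j$. We use two minors.

Let $\mathcal A_0=\{(d-1)e_i+e_c\}$. At the identity, the row $(d-1)e_i+e_c$ has a single nonzero entry, in column $(i,c)$. So $D_{\mathcal A_0}$ is a nonzero constant, by homogeneity. We have $\sum_{\mathcal A_0}a\cdot\alpha=d(n+1)|a|$.

Let $\mathcal A_1$ be obtained from $\mathcal A_0$ by replacing $e_{j+1}+(d-1)e_t$ with $e_j+e_{j+1}+(d-2)e_t$, for all $j\ge0$ and $t\ge j+2$. This increases $\sum a\cdot\alpha$ by
$$\tau(a)=\sum_{t\ge j+2}(a_j-a_t).$$
The new rows vanish at the identity. The columns that belonged to the deleted rows are the $(i,c)$ with $1\le c<i$. On these columns, the linear part of the new row $(j,t)$ consists of $u_{jt}$ in column $(t,j+1)$ and, if $j\ge1$, of $u_{j+1,t}$ in column $(t,j)$. This is a triangular matrix. Hence the part of lowest degree of $D_{\mathcal A_1}$ is a nonzero multiple of $\prod_{t\ge j+2}u_{jt}$. By semicontinuity the divisor of $D_{\mathcal A_1}$ is log canonical at the identity, and by homogeneity it is log canonical everywhere. So $|D_{\mathcal A_1}|^{\eta-1}$ is integrable for $0<\eta<1$.

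Together the two minors give $Q\gg q^{d(n+1)|a|}(q^{\tau(a)}|D_{\mathcal A_1}|)^{1-\eta}$, and therefore
$$P(\Gamma)\ll_\eta q^{-d(n+1)|a|-(1-\eta)\tau(a)}.$$
Since $\sum_{j<t}(a_j-a_t)-\tau(a)=a_0-a_n\le|a|$ and $\tau(a)\le n|a|$, the second assertion follows by taking $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:span}]
By $\GL(V)$-invariance, and because the mild locus is open and defined over $\Q$, it suffices to treat tuples $(e_0,\dots,e_n,l_{n+2},\dots,l_k)$ with algebraic coordinates. Put $s=2k-2\theta(n+1)$, so that $s\ge2\kappa$. Inequality (\ref{eq:crit}) says that, for some small $\eta>0$,
\begin{equation}\label{eq:eta}
s(1-\eta)-K>\theta\big(1-d(n+1)\big)+(1-\theta)n .
\end{equation}
Take any number field containing the coordinates. Let $\F$ be its completion at a prime of residue characteristic so large that the $l_i$ are integral, Lemma \ref{lem:hyper} applies, and $q^\eta\ge2^{c_0+1}$.

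For a lattice $\Gamma$ let $I_\Gamma(g)=\int_\Gamma\psi(g(l))\,dl$, and put $I=I_{\O^{n+1}}$. For $x\in\F_q^{n+1}$ let $I_x(g)$ be the same integral over the residue class $x$. Define
$$\beta(g)=\max_{(x_1,\dots,x_\kappa)\notin B}\ \min_i|I_{x_i}(g)|,$$
an empty maximum being zero. Then $\beta\le1$, and $\beta$ is invariant under adding integral forms to $g$. The map $\Phi_\kappa$ is mild at all lifts of a tuple outside $B$, so $\beta^{2\kappa}$ is integrable by (\ref{eq:L2}).

The set $S=\{x\mid |I_x(g)|>\beta(g)\}$ satisfies $S^\kappa\subset B$. It is therefore covered by $c_0$ proper subspaces of $\F_q^{n+1}$. Inclusion--exclusion over these subspaces gives
$$|I(g)|\le q^{n+1}\beta(g)+2^{c_0}\sup_{\Gamma\subsetneq\O^{n+1}}|I_\Gamma(g)| .$$
Put $M(g)=\sup_\Gamma\vol(\Gamma)^{-\eta}|I_\Gamma(g)|$, which is at most $1$. Apply the last inequality to every $g\circ\gamma_\Gamma$. Since $2^{c_0}q^{-\eta}\le\frac12$, the second term can be absorbed, and we get
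\begin{equation}\label{eq:M}
M(g)\le2q^{n+1}\sup_\Gamma\vol(\Gamma)^{1-\eta}\beta(g\circ\gamma_\Gamma).
\end{equation}

Let $U_j=\O^\times e_j+\varpi\O^{n+1}$ and $J(g)=\prod_{j=0}^n\int_{U_j}\psi(g(l))\,dl$. Each $U_j$ is the difference of two nested lattices, so $|J|\le(2M)^{n+1}$. By (\ref{eq:M}),
$$|J|^2|I|^{2(k-n-1)}\ll|J|^{2\theta}M^s\ll\sum_\Gamma\vol(\Gamma)^{s(1-\eta)}\,|J(g)|^{2\theta}\,\beta(g\circ\gamma_\Gamma)^{2\kappa}.$$
The function $\beta(g\circ\gamma_\Gamma)^{2\kappa}$ is constant on the cosets of $\mathcal B_\Gamma$, and its integral is $\vol(\Gamma)^{-K}\int\beta^{2\kappa}$. By orthogonality of characters, the average of $|J|^2$ on any such coset is at most $P(\Gamma)$. So the average of $|J|^{2\theta}$ is at most $P(\Gamma)^\theta$, and
$$\int|J|^2|I|^{2(k-n-1)}\,dg\ll\sum_\Gamma\vol(\Gamma)^{s(1-\eta)-K}P(\Gamma)^\theta .$$
The sum is finite by (\ref{eq:eta}), Lemma \ref{lem:lattice} and H\"older's inequality. This is condition (\ref{eq:L2}) for $U=\prod U_j\times(\O^{n+1})^{k-n-1}$.
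\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lambda}]
Put $\delta(n,d)=\lfloor K/2\rfloor-\kappa(n,d)$. Proposition \ref{pro:cubic} gives
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|c|}
\hline
$n$ & 2&3&4&5&6&7&8&9& $\ge10$\\
\hline
$\delta(n,3)\ge$ & 1&2&2&3&3&3&3&4& $(3n^2-6n-25)/48$\\
\hline
\end{tabular}
\end{center}
For $n\ge2$ and $d\ge4$, Proposition \ref{pro:horace} gives
\begin{equation}\label{eq:rec}
\delta(n,d)\ge\delta(n,d-1)+\lfloor K(n-1,d)/2\rfloor-\lambda(n-1,d).
\end{equation}

We show by induction on $n$ that $\lambda\le\lfloor K/2\rfloor$ for all $d\ge4$, using Theorem \ref{th:span} with $k=\lfloor K/2\rfloor$. If $\theta=1$, inequality (\ref{eq:crit}) is clear. Otherwise it reads
$$\delta(n,d)\big((d-1)(n+1)-2\big)>(n+1)(n+\epsilon),$$
where $\epsilon\in\{0,1\}$ is the parity of $K$. For $n=1$ this holds because $\delta(1,d)\ge2$. For $n\ge2$, induction and (\ref{eq:rec}) give $\delta(n,d)\ge\delta(n,3)$. The table yields $\delta(n,3)(3n+1)>(n+1)^2$ when $n\neq2,8$. For $n=2,8$ it yields $\delta(n,3)(4n+2)>(n+1)^2$, which settles $d\ge5$. It also yields $\delta(n,3)(3n+1)>n(n+1)$, which settles $d=4$ because $K(2,4)=20$ and $K(8,4)=220$ are even.

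For $n\ge29$ we now have $\delta(n,d)\ge\delta(n,3)\ge5n/3$. So, for $d\ge4$, Theorem \ref{th:span} applies to $k=\lfloor K/2\rfloor-1$, with $\theta=1$. Feeding this into (\ref{eq:rec}) we obtain
$$\delta(n,d)\ge5n/3+d-3\qquad(n\ge30).$$

Let $n\ge30$. If $d=3$, take $k=\lfloor K/2\rfloor-10$. Then $\theta=1$, and (\ref{eq:crit}) follows from $2n>n+21$. If $d\ge4$, take $k=\lfloor(K-1-n-2d)/2\rfloor$. Then $k-\kappa\ge7n/6-4\ge n+1$, so again $\theta=1$. Now (\ref{eq:crit}) follows from $(d-1)(n+1)-2>2n+2d+2$, that is from $(d-3)(n-1)>8$.
\end{proof}

\section{Singularities of the quotient}\label{sec:quot}

We first show that the Fermat Fano scheme $X$ keeps rational singularities when it is sliced. The tool is the minimal exponent $\me_x(f)$ of a function $f$ vanishing at a point $x$ of a smooth variety. It is the negative of the largest root of $b_{f,x}(s)/(s+1)$, where $b_{f,x}$ is the Bernstein--Sato polynomial. It is $\infty$ if $df(x)\neq0$, and we put $\me_x(0)=0$. We use the following facts.
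\begin{itemize}
\item[(i)] $\me_x(f)$ is lower semicontinuous in $x$, and does not increase under restriction to a smooth subvariety \cite{MP}. Adding to $f$ the product of two new variables raises it by one \cite{Sa}.
\item[(ii)] A complete intersection $\{f_1=\dots=f_r=0\}$ of codimension $r$ has rational singularities if and only if $\me(\sum g_jf_j)>r$ on the locus where the new variables $g_j$ are not all zero \cite[Theorem 1.1 and Corollary 1.7]{CDMO}.
\item[(iii)] Near a singular point $x$ of $f$, the largest pole of the distribution $|f|^{2s}/\Gamma(s+1)$ is $-\me_x(f)$ \cite[Theorem 1.1]{DLY}.
\end{itemize}

\begin{proposition}\label{pro:slice}
Assume $m\ge2\lambda+cd+1$. Let $z_1,\dots,z_c$ be local functions on the Grassmannian which vanish at $\Lambda\in X$ and have independent differentials on $T_\Lambda X$. Then $(z_1,\dots,z_c):X\to\A^c$ is FRS at $\Lambda$.
\end{proposition}
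\begin{proof}
Let $l\in\widetilde X$ lie over $\Lambda$, and consider $f=\sum_ig(l_i)$ as a function on $S^dV^*\times V^m$. We first prove that
\begin{equation}\label{eq:me}
\me_{(g,l)}(f)>N+c\qquad\text{for all }g\ne0 .
\end{equation}
Take test functions $\phi_i$ supported near $l_i$, and put $I_i(g)=\int_Ve^{\sqrt{-1}\re g}\phi_i$. Below, $\epsilon>0$ is arbitrarily small.

We have $|I_i(g)|\ll|g|^{-2/d+2\epsilon}$ for $|g|\ge1$. Indeed, after a unitary change of coordinates, $g$ is a polynomial in the first coordinate with leading coefficient comparable to $|g|$. Fix the other coordinates, and cut out smoothly the discs of radius $\rho=|g|^{-1/d+\epsilon}$ around the $d-1$ critical points. These discs contribute $O(\rho^2)$. On the rest, each integration by parts gains a factor $(|g|\rho^d)^{-1}=|g|^{-d\epsilon}$.

By Proposition \ref{pro:freeze} there are two disjoint sets of $\lambda$ indices whose vectors span $V$. Let $S$ be either of them, and let $\Psi(y,y')=\Phi_\lambda(y)-\Phi_\lambda(y')$. Since $\Psi$ is FRS at $(l_S,l_S)$, Lemma \ref{lem:pull} shows that $|\Psi|^{-2N+\epsilon}$ is integrable near this point. For $R\ge1$, integration against a Gaussian gives
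$$\int e^{-|g|^2/R^2}\prod_{i\in S}|I_i(g)|^2\,dg\ll R^{2N}\int e^{-R^2|\Psi|^2/4}\prod_{i\in S}|\phi_i(y_i)\phi_i(y_i')|\ll R^\epsilon .$$
Let $\phi_0$ be a test function on $S^dV^*\setminus\{0\}$, and put $\phi=\phi_0\prod\phi_i$. Apply Cauchy--Schwarz to the two sets of indices, and the decay estimate to the remaining ones, of which there are at least $cd+1$. For $\tau\in\C$ we obtain
$$\Omega(\tau):=\int e^{\sqrt{-1}\re\tau f}\phi=\int\phi_0(g)\prod_iI_i(\tau g)\,dg=O(|\tau|^{-2N-2c-1/d}).$$
Taking the Fourier transform of $|w|^{2s}$ on $\C$ gives, for $-1<\re s<0$ and up to a nowhere vanishing entire factor,
$$\frac1{\Gamma(s+1)}\int|f|^{2s}\phi=\frac1{\Gamma(-s)}\int_\C|\tau|^{-2s-2}\,\Omega(\tau)\,d\tau .$$
So the left side has no pole with $\re s>-N-c-\frac1{2d}$. The products $\phi$ span a dense space of test functions, and (iii) gives (\ref{eq:me}).

Pull the $z_j$ back to $V^m$, include them in a system of local coordinates, and write $f=f_0+\sum z_jf_j$ with $f_0$ independent of the $z_j$. Suppose that $f_0$ is singular at $(g,l)$. There $df=\sum f_j\,dz_j$, and $df$ vanishes on $T_l\widetilde X$. Hence all the $f_j$ vanish at $(g,l)$. Thus $f$ is the restriction of $f_0+\sum z_jz_j'$ to the graph $z_j'=f_j$, near a point with $z=z'=0$. By (i) we get $\me(f)\le\me(f_0)+c$. Therefore $\me(f_0)>N$ at $(g,l)$ for every $g\neq0$. By homogeneity in $g$ and semicontinuity, the same holds over a neighbourhood of $l$.

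To apply (ii), it remains to see that $\Phi_m=0$ has codimension $N$ in $\{z=0\}$ near $l$. Otherwise some component is given, near a general point, by $c'<N$ coordinates $w_j$. Choose $g\ne0$ such that $\langle g,\Phi_m\rangle$, restricted to $\{z=0\}$, is singular at that point. Then $f_0=\sum w_jh_j$ with all $h_j$ vanishing there, and the same argument gives $\me(f_0)\le c'$. This is a contradiction.
\end{proof}

\begin{theorem}\label{th:RT}
Let $n\ge30$, $3\le d\le n+1$ and $m\in\{K-1,K\}$. Then $G_h$ acts on $X$ freely in codimension one, and $X/G_h$ has canonical singularities.
\end{theorem}
\begin{proof}
By Proposition \ref{pro:freeze} and Theorem \ref{th:lambda}, $X$ is a local complete intersection with canonical singularities. It is connected by \cite[Th\'eor\`eme 2.1]{DM}, hence irreducible. For any $n+1$ disjoint pairs of coordinates, $X$ contains a plane spanned by vectors supported on these pairs. A monomial matrix preserving all these planes is scalar. Since $G_h$ contains no nontrivial scalars, it acts faithfully.

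Let $E$ be a prime divisor over $X$, and let $e$ be the order of its inertia group. The corresponding divisor over the quotient has log discrepancy $A_X(E)/e$, with respect to the usual branch boundary. Hence both assertions follow once we prove
\begin{equation}\label{eq:RT}
A_X(E)\ge e .
\end{equation}
We may assume $e>1$. Let $\sigma$ be the generator of the inertia group that acts on the conormal line of $E$ by $\exp(2\pi\sqrt{-1}/e)$. Let $\Lambda$ be a point of the center of $E$; it is fixed by $\sigma$. Say that an eigenvector or eigenfunction has \emph{weight} $w\in[0,1)$ if its eigenvalue is $\exp(2\pi\sqrt{-1}w)$. An eigenfunction $z$ of weight $w$, regular at $\Lambda$, satisfies $\ord_Ez\ge ew$.

A $\sigma$-invariant complement of $\Lambda$ gives an affine chart $\Hom(\Lambda,\C^m/\Lambda)$ of the Grassmannian, on which $\sigma$ acts linearly. Apply Proposition \ref{pro:slice} to eigencoordinates of this chart, and then Lemma \ref{lem:pull} to their product. In view of Theorem \ref{th:lambda}, inequality (\ref{eq:RT}) holds in each of the following situations, where weights are counted with multiplicity:
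\begin{itemize}
\item[($\star$)] $T_\Lambda X$ has two weights $\ge\frac12$;
\item[($\star\star$)] $d=3$ and $T_\Lambda X$ has six weights $\ge\frac16$.
\end{itemize}

The monomial matrix $\sigma$ decomposes into cycles. The eigenvalues of a cycle of length $p$ are the $p$-th roots of some $d$-th root of unity. Multiplying $\sigma$ by a $d$-th root of unity, we arrange that $1$ is a most frequent eigenvalue among the cycles of length one. Let $m_0$ be the number of cycles of length one with eigenvalue $1$.

Choose an eigenbasis $\xi_0,\dots,\xi_n$ of $\Lambda$, where $\xi_a$ has weight $\equiv-\varepsilon_a$ modulo $1$, with $\varepsilon_a\in[0,1)$. For $u\in\C^m$, let $q_u\in S^{d-1}\Lambda^*$ be the restriction of $\partial_u\sum y_i^d$. Then $T_\Lambda X$ is the kernel of
$$\Lambda^*\otimes\C^m\to S^d\Lambda^*,\qquad\xi_a^*\otimes u\mapsto\xi_a^*\,q_u,$$
modulo $\Lambda^*\otimes\Lambda$. If $u$ has weight $\chi$, then $\xi_a^*\otimes u$ has weight $\equiv\varepsilon_a+\chi$. Moreover $q_u$ involves only monomials $(\xi^*)^\alpha$ with $\alpha\cdot\varepsilon\equiv\chi$.

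\begin{case}[all $\varepsilon_a<\frac1{2d}$]
Suppose $\sigma$ has a cycle of length $p\ge2$. This cycle has an eigenvector $u$ of weight in $[\frac12,1-\frac1{2d}]$. Indeed, for $p=2$ its weights are multiples of $\frac1{2d}$, and for $p\ge3$ the interval has length at least $\frac1p$. Then $q_u=0$ and $u\notin\Lambda$. So $\Lambda^*\otimes u\subset T_\Lambda X$, and ($\star$) holds.

Otherwise $\sigma$ is diagonal, and then all $\varepsilon_a=0$. As $\sigma$ is not scalar, some coordinate $y_i$ has weight at least $\frac1d$. It vanishes on $\Lambda$, so Proposition \ref{pro:freeze} applies to $S=\{i\}$. On our chart, the $n+1$ components of $l_i$ have weight at least $\frac1d$. Lemma \ref{lem:pull}, for the ideal of the origin of $V$, gives $A_X(E)\ge e(n+1)/d\ge e$.
\end{case}

\begin{case}[$d\ge4$ and some $\varepsilon_a\ge\frac1{2d}$]
Suppose $m_0\ge3n+2d+2$. Then Proposition \ref{pro:freeze} applies to a set $S$ of $n+2d$ invariant coordinates. On our chart, the entries in row $a$ of the matrix $(l_i)_{i\in S}$ have weight $\varepsilon_a$. So its maximal minors vanish along $E$ to order at least $e/(2d)$. The ideal of maximal minors of a generic $(n+1)\times(n+2d)$ matrix has log canonical threshold $2d$, see \cite{Do}. Lemma \ref{lem:pull} gives (\ref{eq:RT}).

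Otherwise there are at most $d(3n+2d+1)\le d(5n+3)$ cycles of length one. For each $a$, at least a third of the eigenvectors $u$ of each longer cycle give $\xi_a^*\otimes u$ weight $\ge\frac12$. Since $N\le(n+1)K/4$, the number of such weights in $T_\Lambda X$ is at least
$$(n+1)\Big(\frac{K-1-d(5n+3)}3-(n+1)-\frac K4\Big).$$
We have $K/d\ge(n+2)(n+3)(n+4)/24\ge23n+19$. So the bracket is at least $1$, and ($\star$) holds.
\end{case}

\begin{case}[$d=3$ and some $\varepsilon_a\ge\frac16$]
Call $a$ large if $\varepsilon_a\ge\frac16$, and small otherwise. Let $t\ge1$ and $t'=n+1-t$ be the numbers of large and small indices. Let $U$ be spanned by the eigenvectors $\xi_a^*\otimes u$ of the following two kinds:
\begin{itemize}
\item[-] $a$ is large and $\xi_a^*\otimes u$ has weight $\ge\frac16$;
\item[-] $a$ is small and $u$ has weight in $[\frac13,\frac56]$.
\end{itemize}
All weights of $U$ are at least $\frac16$. Let $\nu$ be the dimension of the subspace of $T_\Lambda X$ coming from $U$. If $\nu\ge6$, then ($\star\star$) holds.

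Let $m_0\ge m_1\ge m_2$ count the cycles of length one according to their eigenvalue, and put $m_*=m-m_0-m_1-m_2$. Of the eigenvectors of a longer cycle, at least a half qualify for a given large $a$, and at least a third for a given small $a$. Hence
$$\dim U\ge tm_0+t'm_1+(n+1)m_2+\Big(\frac t2+\frac{t'}3\Big)m_* .$$

If $t\ge\frac25(n+1)$, this is at least $\frac25(n+1)m$. Subtracting $(n+1)^2$ and $N=(n+1)K/3$, we get
$$\nu\ge(n+1)\Big(\frac K{15}-n-\frac75\Big)\ge6 .$$

If $t<\frac25(n+1)$, then $\frac{t'}3-\frac t2>0$ and $\dim U\ge tm+(m-m_0)(\frac{t'}3-\frac t2)$. If $\xi_b$ has weight in $[\frac13,\frac56]$ then $b$ is large, so $U\cap(\Lambda^*\otimes\Lambda)$ has dimension at most $t(n+1)+tt'$. If $u$ has weight at least $\frac13$, every monomial of $q_u$ involves a large index. So the image of $U$ lies in the cubic part of the ideal generated by the large $\xi_a^*$, which has dimension
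$$t\binom{n+2}2-\binom t2(n+1)+\binom t3 .$$
Since $\binom{n+2}2\le m-n-1$, we find
$$\nu\ge t^2+\frac{t(t-3)}2(n+1)-\binom t3+(m-m_0)\Big(\frac{t'}3-\frac t2\Big).$$
For $t\ge3$ this is at least $8$. For $t\le2$ and $m-m_0\ge6$ it is at least $-n+2(n-4)\ge6$.

Finally let $m-m_0\le5$, and fix a large $a$. For the $m_0$ invariant coordinate vectors $u$, the quadrics $q_u$ involve only the $\xi_b^*$ with $\varepsilon_b=0$. There are at most $n$ such indices $b$. The tensors $\xi_a^*\otimes u$ then give
$$\nu\ge m_0-\binom{n+1}2-(n+1)\ge n-4\ge6 .$$
\end{case}
This proves (\ref{eq:RT}) in all cases.
\end{proof}

\section{Rational Connectedness and General Type}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thn:2} and of Theorem \ref{thn:1}.a)]
In both cases of Theorem \ref{thn:2} we have $m\ge2\lambda$, by Theorem \ref{th:lambda}. Proposition \ref{pro:freeze} shows that $X$ has the expected dimension and rational singularities. This dimension is positive and $m>2n+2$. So the Fano scheme of $n$-planes of every hypersurface of degree $d$ in $\P^{m-1}$ is connected \cite[Th\'eor\`eme 2.1]{DM}. Being normal, $X$ is irreducible.

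The schemes $X_F$ form a proper family containing $X$. By Elkik's theorem, the general $X_F$ is also an irreducible local complete intersection with canonical singularities. Its open subset $\Phi_h^{-1}(F)$ is not empty, because $h\ge\lambda$ and a mild map is dominant. Thus $X_F/G_h$ dominates $VSP(F,h)$, and the two are birational if $h\le N$.

If $h>h_0$ then $m>K$, and $X_F$ is a Fano variety by (\ref{eq:can}). Fano varieties with canonical singularities are rationally connected \cite{Zh}. Hence so is $VSP(F,h)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thn:1}.b) and c)]
Let $h\in\{h_0-1,h_0\}$, that is $m\in\{K-1,K\}$. Since $d\le n+1$ we have $h<K\le N$, so $VSP(F,h)$ is birational to $X_F/G_h$. Near the Fermat member these quotients form a flat proper family. Canonical singularities are preserved by small deformations \cite{Km}, and the dimension of the fixed loci is upper semicontinuous. So Theorem \ref{th:RT} shows that, for general $F$, the variety $X_F/G_h$ has canonical singularities and the quotient map is \'etale in codimension one. By (\ref{eq:can}), its canonical class is torsion for $h=h_0$ and ample for $h=h_0-1$. This proves b), and it proves c) for $h=h_0-1$.

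For smaller $h$ we cover a $VSP$ by others with fewer summands, as in \cite[Section 3]{MM}. Take very general $l_1,\dots,l_{h_0-1}\in V$, and put
$$F'=l_1^d+\dots+l_h^d,\qquad F=F'+l_{h+1}^d+\dots+l_{h_0-1}^d .$$
Both forms are very general, by \cite{AH}. Consider the component of $VSP(F',h)$ through $\{[l_1],\dots,[l_h]\}$. Adding the fixed points $[l_{h+1}],\dots,[l_{h_0-1}]$ maps it birationally onto a subvariety of $VSP(F,h_0-1)$ through a very general point. A subvariety through a very general point of a variety of general type is itself of general type. Since $V^h$ is irreducible, the components of the geometric generic fiber of $\Phi_h$ are conjugate. So all components of $VSP(F',h)$ are of general type, and by spreading out the same holds for a general form.
\end{proof}

\begin{remark}\label{rem:MM}
Theorem 2 of \cite{MM} (we follow the numbering of the 2010 preprint) asserts that the components of $VSP(F,h)$ are rationally connected for $h\ge(N-1)/(k+1)$, whenever $0<k<n$ and $k+1$ divides $N-1$. Fix $d\ge3$, and let $n\ge30$ be prime to $d!$. Then $n$ divides $N-1$, so the assertion applies to $k=n-1$ and $h=(N-1)/n$. But this $h$ lies in the range of Theorem \ref{thn:1}.c). For instance, a general cubic in $32$ variables has rank $187$. Its $VSP$ is of general type for $188\le h\le528$, has Kodaira dimension zero for $h=529$, and is rationally connected for $h\ge530$. The bound asserted in \cite{MM} is $h\ge193$. The argument given there passes from rational chain connectedness to rational connectedness on a singular parameter space, an implication which is not valid in general.
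\end{remark}

\end{document}
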